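\documentclass[11pt]{amsart}

\usepackage{amssymb,amsthm,amsmath,hyperref}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\her}{\mathrm{her}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\U}{\mathrm{U}^0}
\newcommand{\GL}{\mathrm{GL}^0}
\newcommand{\Cstar}{\mathrm{C}^*}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Quasi-states on pure $\Cstar$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

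\begin{document}

\begin{abstract}
On a unital pure $\Cstar$-algebra, a positive functional that is additive on commuting elements is the sum of a linear functional and a 2-quasitrace. In particular, Gleason's theorem holds for the Jiang--Su algebra and for the reduced $\Cstar$-algebras of the nonabelian free groups.
\end{abstract}

\maketitle

\section{Introduction}

We study the Mackey--Gleason problem for $\Cstar$-algebras, also called the quasi-linearity problem. It asks when a positive functional that is additive on commuting selfadjoint elements must be linear. Such functionals need not be linear on $M_2$, but Gleason \cite{gleason} proved that they are linear on $M_n$ for $n\geq 3$. Christensen \cite{christensen} and Yeadon \cite{yeadon} extended this to von Neumann algebras with no summand of type $\mathrm I_2$, and Bunce and Wright \cite{bw92} then treated bounded functionals that are not positive. For $\Cstar$-algebras the problem was taken up by Aarnes \cite{aarnes69,aarnes70}. Bunce and Wright \cite{bw96} showed that, in the absence of a quotient $M_2$, linearity is equivalent to uniform weak continuity on the unit ball, and Hamhalter \cite{hamhalter15} obtained results for $\mathrm{AW}^*$-algebras. The positive answers known to us either rely on a large supply of projections or assume some continuity of the functional. They do not decide the problem for the Jiang--Su algebra $\ZZ$ or for $\Cstar_r(\mathbb F_n)$, which have no nontrivial projections. Here we solve it for all unital pure $\Cstar$-algebras.

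We use the following terminology. Let $A$ be a unital $\Cstar$-algebra. A function $f\colon A_\sa\to\R$ is \emph{linear on} a $\Cstar$-subalgebra $D$ if its restriction to $D_\sa$ is real linear. It is \emph{quasi-linear} if it is linear on every commutative $\Cstar$-subalgebra. (Aarnes considered only singly generated subalgebras.) A \emph{quasi-state} is a quasi-linear function $\rho$ such that $\rho(A_+)\subseteq[0,\infty)$ and $\rho(1)=1$. The algebra $A$ is \emph{pure}, in the sense of Winter \cite{winter}, if its Cuntz semigroup is almost unperforated and almost divisible. Our main result is the following.

\begin{theorem}\label{main}
Let $A$ be a unital pure $\Cstar$-algebra. Every quasi-state on $A$ has the form $\varphi+\tau$, where $\varphi$ is a bounded selfadjoint linear functional and $\tau$ is a bounded 2-quasitrace.

Consequently, all quasi-states on $A$ are linear if and only if all bounded 2-quasitraces on $A$ are traces. This is the case if $A$ is exact, and also if $A$ has strict comparison of positive elements by traces.
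\end{theorem}

No continuity is assumed of the quasi-state, and $A$ need not be simple, separable or nuclear. Pureness is used only to obtain a unital homomorphism from one dimension drop algebra into $A$. The decomposition therefore also holds in $M_n(B)$ for every unital $\Cstar$-algebra $B$ and every $n\geq 240$ (Theorem \ref{general}). We do not treat non-unital algebras, functionals that are not positive, or algebras that admit no such homomorphism.

We use results from the work of Ng and Robert on sums of commutators \cite{ngrobert}. They showed that a unital pure $\Cstar$-algebra contains homomorphic images of the dimension drop algebras. They used these to cut an arbitrary commutator into a bounded number of pieces, and to reduce each piece to square zero elements, mostly by placing it in a matrix algebra. Square zero elements also appear in our treatment of a nonlinear functional: we prove additivity on the elements $z+z^*$, with $z$ in an off-diagonal corner of a matrix algebra, and then assemble the corners. As in \cite{ngrobert}, an estimate that gains a fixed proportion is then improved to an exact statement. What remains at the end is a 2-quasitrace, to which their theorem on strict comparison by traces applies.

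For multiplicative maps the quasitrace disappears:

\begin{theorem}\label{jordan}
Let $A$ and $B$ be unital $\Cstar$-algebras, with $A$ pure. Let $\Phi\colon A_\sa\to B_\sa$ be a unital map that is linear and multiplicative on every commutative $\Cstar$-subalgebra of $A$. Then $\Phi$ is linear, and hence is a Jordan homomorphism.
\end{theorem}

It follows that the Jordan structure of a unital pure $\Cstar$-algebra is determined by the ordered set of its commutative subalgebras. This was known for von Neumann algebras \cite{doring-harding} and for $\mathrm{AW}^*$-algebras \cite{hamhalter15}, apart from low-dimensional exceptions.

The sections are arranged as follows. Section \ref{small} introduces small subalgebras and shows that on them the failure of additivity is unitarily invariant. In Section \ref{quasitraces} we attribute this failure to a 2-quasitrace. Section \ref{proof} passes from small subalgebras to the whole algebra and proves Theorem \ref{main}. Theorem \ref{jordan} is proved in Section \ref{maps}. In the last section we use the compactness argument of \cite{ngrobert} to obtain an approximate version of Theorem \ref{main}, with constants that do not depend on the algebra.

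\section{Small subalgebras}\label{small}

Throughout, $A$ is a unital $\Cstar$-algebra, and homomorphisms between $\Cstar$-algebras are $*$-homomorphisms. We write $\her(a)=\overline{aAa}$ for $a\in A_+$, and $\Ad_u(a)=uau^*$. The identity components of the unitary group and of the invertible group are $\U(A)$ and $\GL(A)$. A quasi-state satisfies $|\rho(a)|\leq\|a\|$, since its restriction to $\Cstar(1,a)$ is a state. In this section the matrix units $e_{kl}$ of $M_5$ are indexed by $0,\dots,4$.

\begin{definition}\label{defsmall}
A $\Cstar$-subalgebra $D\subseteq A$ is \emph{small} if there exist a $\Cstar$-algebra $B$ with $D\subseteq B\subseteq A$, an element $g\in B_+$ such that $gx=x$ for all $x\in D$, and a homomorphism $\pi\colon M_5(B)\to A$ such that $\pi(x\otimes e_{00})=x$ for all $x\in B$.
\end{definition}

Subalgebras and unitary conjugates of small subalgebras are small. For the rest of this section we fix $D,B,g,\pi$ as above and a quasi-state $\rho$ on $A$. We use $\pi$ to identify $M_5(B)$ with a subalgebra of $A$. For a column $\xi\in B^4$, put $|\xi|=(\xi^*\xi)^{1/2}$ and
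\[
\widehat\xi=\begin{pmatrix}0&\xi^*\\ \xi&0\end{pmatrix}\in M_5(B),
\qquad F(\xi)=\rho(\widehat\xi\,).
\]
Then $|F(\xi)|\leq\|\xi\|$ and $F(t\xi)=tF(\xi)$ for $t\in\R$. Polar decompositions $\xi=v|\xi|$ are taken in $(B^{**})^4$.

\begin{lemma}\label{basic}
The function $F$ has the following properties.
\begin{enumerate}[(i)]
\item Let $C\subseteq B$ be a commutative $\Cstar$-subalgebra. Let $v\in(B^{**})^4$ satisfy $vc\in B^4$ and $v^*vc=c$ for all $c\in C$. Then $c\mapsto F(vc)$ is linear on $C_\sa$.
\item If $\xi^*\eta=0$ and $|\xi|=|\eta|$, then $F(s\xi+t\eta)=sF(\xi)+tF(\eta)$ for all $s,t\in\R$.
\item If $\xi_i^*\xi_j=0$ and $\xi_i\xi_j^*=0$ for all $i\neq j$, then $\sum_{i=1}^n|F(\xi_i)|\leq\max_i\|\xi_i\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $c,c'\in C_\sa$, the product of $\widehat{vc}$ and $\widehat{vc'}$ is $\mathrm{diag}(cc',vcc'v^*)$. So these elements commute.

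(ii) Write $\xi=vr$ and $\eta=wr$, where $r=|\xi|$, and let $p\in B^{**}$ be the support projection of $r$. The columns
\[
V_0=\begin{pmatrix}p\\0\end{pmatrix},\quad V_1=\begin{pmatrix}0\\v\end{pmatrix},\quad V_2=\begin{pmatrix}0\\w\end{pmatrix}
\]
satisfy $V_k^*V_l=\delta_{kl}p$. Hence $\Lambda(m)=\sum_{k,l}m_{kl}V_krV_l^*$ defines a positive linear map $M_3\to M_5(B)$ that takes commuting matrices to commuting elements. Thus $\rho\circ\Lambda$ is positive and quasi-linear on $M_3$. By Gleason's theorem \cite{gleason}, it is linear. Since $\Lambda(e_{01}+e_{10})=\widehat\xi$ and $\Lambda(e_{02}+e_{20})=\widehat\eta$, the assertion follows.

(iii) The elements $\widehat\xi_i$ are pairwise orthogonal. For a suitable choice of signs, the sum in question equals $\rho(\sum_i\pm\widehat\xi_i)$.
\end{proof}

The next lemma weakens the hypothesis $|\xi|=|\eta|$ in (ii). We compare two nearby directions through a third one that makes the same constant angle with both. This adapts the use of isoclinic projections in the von Neumann algebra case \cite{christensen,yeadon}.

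\begin{lemma}\label{commuting}
Let $\xi,\eta\in B^4$ have last coordinate $0$. Suppose that $\xi^*\eta=0$ and that $|\xi|$ commutes with $|\eta|$. Then $F(\xi+\eta)=F(\xi)+F(\eta)$.
\end{lemma}

\begin{proof}
Let $C=\Cstar(|\xi|,|\eta|)=C_0(\Omega)$. We can write $|\xi|=r\cos\theta$ and $|\eta|=r\sin\theta$, with $r\in C$ strictly positive and $\theta\colon\Omega\to[0,\pi/2]$ continuous. Let $\xi=v|\xi|$ and $\eta=w|\eta|$ be the polar decompositions. Then $v^*w=0$, while $v^*v$ and $w^*w$ are the characteristic functions of $\{\theta<\pi/2\}$ and $\{\theta>0\}$. Also, $vc\in B^4$ for $c\in C_0(\{\theta<\pi/2\})$, and $wc\in B^4$ for $c\in C_0(\{\theta>0\})$.

Let $e$ be the fourth standard basis column, which is orthogonal to $v$ and $w$. All inner products among $v,w,e$ lie in the commutative algebra generated by $C^{**}$ and $1$. We may therefore compute with these columns as with vector-valued functions on $\Omega$. Put $u=v\cos\theta+w\sin\theta$, so that $ur=\xi+\eta$.

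Fix $N\geq2$ and let $\epsilon=\pi/(2N)$. For $j=0,\dots,N$ put
\[
\theta_j=j\epsilon,\quad \Omega_j=\{|\theta-\theta_j|<\epsilon\},\quad
r_j=r\Big(1-\frac{|\theta-\theta_j|}{\epsilon}\Big)_+,\quad
u_j=v\cos\theta_j+w\sin\theta_j .
\]
Then $r_j\in C_0(\Omega_j)$ and $\sum_jr_j=r$. For $c\in C_0(\Omega_j)$, both $uc$ and $u_jc$ belong to $B^4$. This includes the cases $j=0$ and $j=N$, because $u_0=v$ and $u_N=w$. On $\Omega_j$, the columns $u$ and $u_j$ are unit vectors with inner product $\cos(\theta-\theta_j)$.

On $\Omega_j$, define $\kappa_j=\cos\frac{\theta-\theta_j}{2}$, so that $\kappa_j>\cos\epsilon$, and
\[
\zeta_j=(u+u_j)\frac{\cos\epsilon}{2\kappa_j^2}+e\Big(1-\frac{\cos^2\epsilon}{\kappa_j^2}\Big)^{1/2}.
\]
This is a unit vector, and $u^*\zeta_j=u_j^*\zeta_j=\cos\epsilon$. Hence
\[
\zeta_j=u\cos\epsilon+y_j\sin\epsilon=u_j\cos\epsilon+y_j'\sin\epsilon,
\]
where $y_j$ and $y_j'$ are unit vectors orthogonal to $u$ and $u_j$, respectively. Multiply by $r_j$ and apply Lemma \ref{basic} (ii) to both expressions. This gives
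\[
|F(ur_j)-F(u_jr_j)|\leq\big(|F(y_jr_j)|+|F(y_j'r_j)|\big)\tan\epsilon .
\]
We have $r_jr_k=0$ for $|j-k|\geq2$. So Lemma \ref{basic} (iii) applies to the columns $y_jr_j$ with $j$ of a fixed parity, and likewise to the columns $y_j'r_j$. Therefore
\begin{equation}\label{sumestimate}
\sum_{j=0}^N|F(ur_j)-F(u_jr_j)|\leq4\|r\|\tan\epsilon .
\end{equation}

By Lemma \ref{basic} (i), $\sum_jF(ur_j)=F(\xi+\eta)$. By parts (ii) and (i) of the same lemma,
\[
\sum_{j=0}^NF(u_jr_j)=F(vc')+F(wc''),\qquad
c'=\sum_{j<N}r_j\cos\theta_j,\quad c''=\sum_{j>0}r_j\sin\theta_j .
\]
Since $\|c'-|\xi|\|\leq\epsilon\|r\|$, part (i) gives $|F(vc')-F(\xi)|\leq\epsilon\|r\|$. Similarly, $|F(wc'')-F(\eta)|\leq\epsilon\|r\|$. Combining these estimates with \eqref{sumestimate} and letting $N\to\infty$ proves the lemma.
\end{proof}

\begin{theorem}\label{corners}
The function $a\mapsto\rho(a\otimes e_{00})-\rho(a\otimes e_{11})$ is linear on $D_\sa$.
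\end{theorem}

\begin{proof}
Let $\alpha_1,\alpha_2,\alpha_3$ be any orthonormal basis of $\R^3\oplus0\subseteq\R^4$. We first show that
\begin{equation}\label{orthogonal}
F(\alpha_1x+\alpha_2y)=F(\alpha_1x)+F(\alpha_2y)\qquad(x,y\in D).
\end{equation}
Denote the difference of the two sides by $d(x,y)$. Put $\lambda=\|x\|^2+\|y\|^2$ and
\[
z=(\lambda g^2-x^*x-y^*y)^{1/2}\in B.
\]
This is defined because $x=xg$ and $y=yg$. Write $X=\alpha_1x$, $Y=\alpha_2y$ and $Z=\alpha_3z$. Then $|X+Y+Z|^2=\lambda g^2$, and $g$ commutes with $D$. So for each of the three columns $X,Y,Z$, its modulus commutes with the modulus of the sum of the other two. By Lemma \ref{commuting},
\[
F(X+Y)+F(Z)=F(X)+F(Y+Z)=F(Y)+F(X+Z).
\]
It follows that
\[
d(x,y)=F(Y+Z)-F(Y)-F(Z)=F(X+Z)-F(X)-F(Z).
\]
The element $z$ does not change when $x$ or $y$ changes sign. Thus $d(x,y)$ is even in $x$ and even in $y$. But $d(-x,-y)=-d(x,y)$, because $F$ is odd. Hence $d(x,y)=0$.

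Now take the standard basis, and put $\beta_k(x)=F(\alpha_kx)$ and $\alpha_\pm=(\alpha_1\pm\alpha_2)/\sqrt2$. We have
\[
\alpha_1x+\alpha_2y=\alpha_+\frac{x+y}{\sqrt2}+\alpha_-\frac{x-y}{\sqrt2}.
\]
Applying \eqref{orthogonal} to both sides, and then Lemma \ref{basic} (ii), we obtain
\[
2\beta_1(x)+2\beta_2(y)=\beta_1(x+y)+\beta_2(x+y)+\beta_1(x-y)-\beta_2(x-y).
\]
Add to this the same identity with $-y$ in place of $y$. The result is
\[
2\beta_1(x)=\beta_1(x+y)+\beta_1(x-y).
\]
Since $\beta_1$ is homogeneous, it is real linear on $D$. In particular, $a\mapsto\rho(a\otimes(e_{01}+e_{10}))$ is linear on $D_\sa$.

The argument applies equally after composing $\pi$ with conjugation by a scalar unitary matrix. Choose one that takes $e_{01}+e_{10}$ to $e_{00}-e_{11}$. Since $a\otimes e_{00}$ and $a\otimes e_{11}$ commute, the theorem follows.
\end{proof}

\begin{corollary}\label{localinvariance}
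If $D$ is small, $\rho$ is a quasi-state, and $u\in1+D$ is a unitary, then $\rho\circ\Ad_u-\rho$ is linear on $D$.
\end{corollary}

\begin{proof}
The automorphism $\Ad_u$ fixes $a\otimes e_{11}$ for all $a\in D$. Apply Theorem \ref{corners} to $\rho\circ\Ad_u$ and to $\rho$, and subtract.
\end{proof}

\section{Quasitraces}\label{quasitraces}

A bounded quasitrace on a $\Cstar$-algebra $D$ is a positive quasi-linear function $\tau$, bounded on the unit ball, such that $\tau(x^*x)=\tau(xx^*)$ for all $x$. It is a \emph{2-quasitrace} if it extends from the top left corner to a quasitrace on $M_2(D)$. We allow $\tau=0$. We shall use the following known facts.

\begin{enumerate}[(Q1)]
\item A bounded 2-quasitrace is continuous, and it satisfies $\tau(a+b)\leq2(\tau(a)+\tau(b))$ for all $a,b\geq0$ \cite{blackadar-handelman,haagerup}.
\item A lower semicontinuous 2-quasitrace on a full hereditary subalgebra $\her(s)\subseteq A$ extends to a lower semicontinuous 2-quasitrace on $A$. Indeed, such quasitraces correspond to functionals on the Cuntz semigroup \cite[Proposition 4.2]{ers}, and the inclusion induces an isomorphism of Cuntz semigroups.
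\item Bounded 2-quasitraces on a unital exact $\Cstar$-algebra are traces \cite{haagerup}.
\item If $A$ has strict comparison of positive elements by traces, then its lower semicontinuous 2-quasitraces are traces \cite[Theorem 3.6]{ngrobert}.
\end{enumerate}

In (Q4), the hypothesis means that $a$ is Cuntz smaller than $b$ whenever $a,b\in(A\otimes\mathcal K)_+$ and, for some $\gamma>0$, one has $d_\tau(a)\leq(1-\gamma)d_\tau(b)$ for all lower semicontinuous $[0,\infty]$-valued traces $\tau$.

We also need the fixed point theorem of Bader, Gelander and Monod \cite[Theorem A]{bgm}, in the following form: \emph{a group of affine isometries of the predual of a von Neumann algebra has a fixed point if it has a bounded orbit.}

\begin{proposition}\label{localdecomposition}
Let $D\subseteq A$ be a $\Cstar$-subalgebra. Suppose that the inclusion of $D$, regarded as the top left corner of $M_4(D)$, extends to a homomorphism $M_4(D)\to A$ with small range. Then for every quasi-state $\rho$ on $A$ there is a bounded 2-quasitrace $\tau$ on $D$ such that $\rho-\tau$ is linear on $D$.
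\end{proposition}

\begin{proof}
Identify $E=M_4(D)$ with its image in $A$, and let $G$ be the group of unitaries in $1+E$. By Corollary \ref{localinvariance}, for each $u\in G$ the function $\rho\circ\Ad_u-\rho$ defines a selfadjoint functional $c(u)\in E^*$ of norm at most $2$. We have $c(uv)=c(u)\circ\Ad_v+c(v)$. So the maps
\[
\psi\mapsto\psi\circ\Ad_u+c(u)\qquad(u\in G)
\]
form a group of affine isometries of $E^*$, and the orbit of $0$ is bounded. Let $\psi$ be a fixed point. Replacing it by its selfadjoint part, we may assume that it is selfadjoint. Then $\sigma=\rho+\psi$ is a bounded quasi-linear function on $E_\sa$ that is invariant under $G$.

We now make $\sigma$ positive on the corner $E_0=M_2(D)\oplus0$ by adding a trace. Let $\omega$ be the negative part of $\psi$, regarded as a normal positive functional on $M=E^{**}$. Let $z$ be the central projection for which $zM$ is finite and $(1-z)M$ is properly infinite, and let $T$ be the center-valued trace of $zM$. Then $\tau_0(x)=\omega(T(zx))$ is a bounded trace on $E$.

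Fix $a\in(E_0)_+$. For $u\in G$ we have
\[
\sigma(a)=\sigma(uau^*)\geq\psi(uau^*)\geq-\omega(uau^*).
\]
By Kaplansky's density theorem, $G$ is strong$^*$ dense in the unitary group of $M$. Hence $\sigma(a)\geq-\omega(y)$ for every $y$ in the $\sigma$-weakly closed convex hull $K$ of the unitary orbit of $a$ in $M$. The set $K$ is the sum of the corresponding sets for $za$ in $zM$ and for $(1-z)a$ in $(1-z)M$.

The first of these sets contains $T(za)$, by Dixmier's averaging theorem. The second contains $0$. Indeed, $(1-z)a$ is supported on a projection equivalent to its complement in $(1-z)M$. In a properly infinite algebra, such a projection has an infinite sequence of pairwise orthogonal unitary conjugates. Thus $T(za)\in K$, and $\sigma(a)\geq-\tau_0(a)$. So $\tau=\sigma+\tau_0$ is positive on $E_0$.

It remains to check the trace property on $E_0$. Write $E=M_2(E_0)$. Let $x\in E_0$ have polar decomposition $v|x|$, and let $\epsilon>0$. Choose a continuous function $k\geq0$ with $k(0)=0$ and $k=1$ on $[\epsilon^{1/2},\infty)$, and put
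\[
y=\begin{pmatrix}0&0\\vk(|x|)&0\end{pmatrix}\in E.
\]
The unitary $\exp(\frac\pi2(y-y^*))\in G$ conjugates $(x^*x-\epsilon)_+\oplus0$ to $0\oplus(xx^*-\epsilon)_+$. The same construction for $|x^*|$ conjugates $(xx^*-\epsilon)_+\oplus0$ to this element. Hence $\tau((x^*x-\epsilon)_+)=\tau((xx^*-\epsilon)_+)$. Since $\tau$ is bounded and linear on commutative subalgebras, we may let $\epsilon\to0$.

So $\tau$ is a quasitrace on $M_2(D)$, and its restriction to $D$ is a bounded 2-quasitrace. Finally, $\rho-\tau=-\psi-\tau_0$ is linear on $D$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

The dimension drop algebra $\ZZ_{p,q}$ is defined by
\[
\ZZ_{p,q}=\{f\in C([0,1],M_p\otimes M_q)\mid f(0)\in M_p\otimes1,\ f(1)\in1\otimes M_q\}.
\]
By \cite[Proposition 4.9]{ngrobert}, a unital pure $\Cstar$-algebra receives a unital homomorphism from $\ZZ_{n,n+1}$ for every $n$. Until the end of the proof of Theorem \ref{general}, we assume only that there is a unital homomorphism $\ZZ_{p,q}\to A$ for some $p,q\geq240$.

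\begin{lemma}\label{partition}
There exist commuting elements $e_1,\dots,e_m\in A_+$ with sum $1$, and a subalgebra $D=\her(s)$, with the following properties. Here $A_I=\her(\sum_{i\in I}e_i)$ for $I\subseteq\{1,\dots,m\}$.
\begin{enumerate}[(i)]
\item $D$ is small and satisfies the hypothesis of Proposition \ref{localdecomposition}.
\item If $|I|\leq6$, then $A_I\subseteq wDw^*$ for some $w\in\U(A)$. In particular, $A_I$ is small and $D$ is full.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct the elements in $\ZZ_{p,q}$ and use the same names for their images in $A$. Choose a continuous $h\colon[0,1]\to[0,1]$ equal to $1$ on $[0,\frac25]$ and to $0$ on $[\frac35,1]$. Let $e_1,\dots,e_m$, with $m=p+q$, be the elements
\[
a_i=h\,(e_{ii}\otimes1)\quad(1\leq i\leq p),\qquad b_j=(1-h)(1\otimes e_{jj})\quad(1\leq j\leq q).
\]
Put $s=\sum_{i=1}^6(a_i+b_i)$ and $D=\her(s)$.

(ii) Write a permutation matrix in $M_p$ as $\exp(\mathrm iH)$ with $H$ selfadjoint. Let $k$ be a continuous real function equal to $1$ on $[0,\frac35]$ and to $0$ at $1$. The unitary $\exp(\mathrm ikH)\otimes1\in\U(\ZZ_{p,q})$ permutes the $a_i$ and fixes the $b_j$. The $b_j$ can be permuted in the same way. So any six of the $e_i$ can be moved simultaneously among $a_1,\dots,a_6,b_1,\dots,b_6$.

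(i) Let $P_0=\sum_{i\leq6}e_{ii}\otimes1$, $P_1=\sum_{j\leq6}1\otimes e_{jj}$ and $P=P_0\vee P_1$. Let $g\in\ZZ_{p,q}$ equal $P_0$ on $[0,\frac14]$, $P$ on $[\frac13,\frac23]$ and $P_1$ on $[\frac34,1]$, and be affine on the two remaining intervals. Then $gs=s$. We claim that there are unitaries $U_1=1,U_2,\dots,U_{20}\in\ZZ_{p,q}$ such that the elements $U_lgU_l^*$ are pairwise orthogonal.

We have $20\operatorname{rank}P\leq120(p+q)\leq pq$. So on $[\frac14,\frac34]$ we can take constant unitaries $X_l$, with $X_1=1$, that conjugate $P$ to pairwise orthogonal projections. Since $p\geq120$, there are also unitaries $Y_l\in M_p\otimes1$, with $Y_1=1$, that conjugate $P_0$ to pairwise orthogonal projections.

Let $\mathcal H$ be the connected group of unitaries that act as the identity on the range of $P_0$. There is $S\in\mathcal H$ with $SX_lP_0=Y_lP_0$ for all $l$. Thus $Y_l=SX_lT_l$, where $T_l\in\mathcal H$ and $T_1=S^{-1}$. Join $S$ and the $T_l$ to $1$ within $\mathcal H$, keeping $T_1=S^{-1}$. This gives a path from $(Y_l)$ to $(X_l)$ along which the conjugates of $P_0$ remain orthogonal. We use this path on $[0,\frac14]$ and treat $[\frac34,1]$ in the same way. The claim follows.

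Put $B=\her(g)$. The formula $(x_{kl})\mapsto\sum_{k,l}U_kx_{kl}U_l^*$ defines a homomorphism $M_{20}(B)\to A$ that extends the inclusion of the top left corner. Since $M_{20}(B)=M_5(M_4(B))$, and $g\otimes1_4$ acts as a unit on $M_4(D)$, the image of $M_4(D)$ is small. So is its subalgebra $D$.
\end{proof}

We fix $e_1,\dots,e_m$ and $D$ as in the lemma. Call a unitary \emph{elementary} if it has the form $\exp(\mathrm ih)$, where $h$ is selfadjoint and belongs to $A_J$ for some $J$ with $|J|\leq2$.

\begin{lemma}\label{invariance}
Every $w\in\U(A)$ is a product of elementary unitaries. Moreover, $\rho\circ\Ad_w-\rho$ is linear on $A_I$ for every quasi-state $\rho$ and every $I$ with $|I|\leq4$.
\end{lemma}

\begin{proof}
Taking the factors in a fixed order, consider the smooth map
\[
A_\sa\ni h\mapsto\prod_{i,j=1}^m\exp\Big(\frac{\mathrm i}{2}(e_ihe_j+e_jhe_i)\Big)\in\U(A).
\]
Its factors are elementary, and its derivative at $0$ is $h\mapsto\mathrm ih$. By the inverse function theorem, its range contains a neighborhood of $1$. This proves the first assertion.

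For the second, we use induction on the number of elementary factors. Let $w=vu$, where $u\in1+A_J$ is elementary, and put $\rho'=\rho\circ\Ad_v$. Then
\[
\rho\circ\Ad_w-\rho=(\rho'\circ\Ad_u-\rho')+(\rho\circ\Ad_v-\rho).
\]
The first term is linear on the small subalgebra $A_{I\cup J}$, by Corollary \ref{localinvariance}. The second is linear on $A_I$ by induction.
\end{proof}

\begin{lemma}\label{gluing}
Let $\rho$ be a quasi-state and $\tau$ a bounded 2-quasitrace on $A$. Suppose that $f=\rho-\tau$ is linear on $D$. Then there is a bounded selfadjoint linear functional $\varphi$ on $A$ that agrees with $f$ on $wA_Iw^*$ whenever $w\in\U(A)$ and $|I|\leq4$.
\end{lemma}

\begin{proof}
Let $|I|\leq4$. Since $\tau$ is unitarily invariant, Lemma \ref{invariance} shows that $f\circ\Ad_w-f$ is linear on $A_I$ for all $w\in\U(A)$. By Lemma \ref{partition} (ii), $f\circ\Ad_w$ is linear on $A_I$ for one such $w$, and hence for all of them. Thus $f$ is linear on each $wA_Iw^*$.

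For $w\in\U(A)$ we can therefore define a bounded linear functional $\varphi_w$ on $A_\sa$ by
\[
\varphi_w(wyw^*)=\sum_{i,j=1}^mf\Big(\frac12w(e_iye_j+e_jye_i)w^*\Big).
\]
The $e_i$ commute, so multiplication by each of them preserves $A_I$. If $y\in A_I$ and $|I|\leq4$, then all the arguments of $f$ in this formula belong to $wA_Iw^*$, and their sum is $wyw^*$. Hence $\varphi_w=f$ on $wA_Iw^*$.

Let $u\in1+A_J$ be elementary. If $|I|\leq2$, then
\[
(wu)A_I(wu)^*\subseteq wA_{I\cup J}w^*,
\]
and so $\varphi_{wu}=f=\varphi_w$ on $(wu)A_I(wu)^*$. As $I$ varies, the selfadjoint parts of these subalgebras span $A_\sa$. Thus $\varphi_{wu}=\varphi_w$. By Lemma \ref{invariance}, $\varphi_w=\varphi_1$ for all $w\in\U(A)$, and we take $\varphi=\varphi_1$.
\end{proof}

To reach arbitrary elements we use a theorem of R{\o}rdam and Pedersen on polar decompositions \cite{rordam88,pedersen}. We recall its proof, since we need to know the component of the unitary.

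\begin{lemma}\label{polar}
Let $x$ belong to the closure of $\GL(A)$, and let $\epsilon>0$. Then there is $u\in\U(A)$ such that $u(x^*x-\epsilon)_+u^*=(xx^*-\epsilon)_+$.
\end{lemma}

\begin{proof}
Write $x=v|x|$ and put $\delta=\epsilon^{1/2}/4$. For $k=1,2,3$, choose a continuous $h_k\colon[0,\infty)\to[0,1]$ equal to $0$ on $[0,k\delta]$ and to $1$ on $[(k+1)\delta,\infty)$. Put $x_k=h_k(|x|)|x|^{-1}v^*\in A$. Then $\|x_1\|\leq1/\delta$, $x_kx=h_k(|x|)$ and $xx_k=h_k(|x^*|)$.

Choose $y\in\GL(A)$ with $\|x-y\|<\delta$. The element $y_1=(1-(x-y)x_1)^{-1}y$ belongs to $\GL(A)$ and satisfies $y_1h_2(|x|)=xh_2(|x|)$. The element $n=x_3y_1(1-h_2(|x|))$ has square zero. So
\[
y_2=y_1(1-n)=y_1-h_3(|x^*|)\,y_1\,(1-h_2(|x|))
\]
also belongs to $\GL(A)$. For every continuous real function $f$ vanishing on $[0,4\delta]$ we have
\[
y_2f(|x|)=xf(|x|),\qquad f(|x^*|)y_2=f(|x^*|)x.
\]
These identities give $y_2^*y_2f(|x|)=|x|^2f(|x|)$ for all such $f$. Hence the unitary $u=y_2|y_2|^{-1}\in\U(A)$ satisfies $uf(|x|)=vf(|x|)$. Take $f(t)=(t^2-\epsilon)_+^{1/2}$.
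\end{proof}

\begin{proposition}\label{global}
Let $\rho$ be a quasi-state and $\tau$ a bounded 2-quasitrace on $A$. If $\rho-\tau$ is linear on $D$, then it is linear on $A$.
\end{proposition}

\begin{proof}
Let $\varphi$ be given by Lemma \ref{gluing}, and put $\Delta=\rho-\tau-\varphi$. This function is quasi-linear and vanishes on each $wA_{\{i\}}w^*$ with $w\in\U(A)$. In particular,
\[
\Delta(1)=\sum_i\Delta(e_i)=0.
\]
It suffices to show that $\Delta\geq0$ on $A_+$. Indeed, for $0\leq a\leq1$ the numbers $\Delta(a)$ and $\Delta(1-a)$ will then be nonnegative with sum zero.

Let $\varphi=\varphi_+-\varphi_-$ be the Jordan decomposition, and put $\nu=\varphi_++\varphi_-+\tau$. Since $\rho$ is positive, $\Delta+\nu\geq0$ on $A_+$. Let $\lambda$ be the least nonnegative number such that
\[
\rho'=\Delta+\lambda\nu
\]
is nonnegative on $A_+$. We show that $\lambda$ can be reduced by a fixed proportion.

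Let $b$ and $g$ be positive contractions with $gb=b$. We have $b^2=\sum_ibe_ib$. By (Q1), there is an index $i$ such that
\[
\nu(be_ib)\geq\gamma\nu(b^2),\qquad\text{where }\gamma=\frac1{m2^m}.
\]
The element $x=e_i^{1/2}b$ is a product of two positive elements, so it lies in the closure of $\GL(A)$. Also, $x^*x=be_ib$ and $xx^*\in A_{\{i\}}$. By Lemma \ref{polar}, $\Delta$ vanishes on $c=(be_ib-\epsilon)_+$ for every $\epsilon>0$. Since $c$ is a positive contraction with $gc=c$, it commutes with $g$ and satisfies $c\leq g$. Therefore $\rho'(g)\geq\rho'(c)=\lambda\nu(c)$. Letting $\epsilon\to0$, we get
\begin{equation}\label{proportion}
\rho'(g)\geq\gamma\lambda\nu(b^2).
\end{equation}

Now let $0\leq a\leq1$ and $N\in\N$. Put $g_j=\min(1,(Na-j)_+)$ for $j=0,\dots,N$. Then $g_jg_{j+1}=g_{j+1}$, and
\[
\sum_{j=0}^{N-1}g_j=Na,\qquad\sum_{j=0}^{N-1}g_{j+1}=(Na-1)_+.
\]
Apply \eqref{proportion} with $g=g_j$ and $b=g_{j+1}^{1/2}$, and sum over $j$. This gives $\rho'(a)\geq\gamma\lambda\nu((a-\frac1N)_+)$. Letting $N\to\infty$, we find that $\Delta+(1-\gamma)\lambda\nu\geq0$ on $A_+$. By minimality, $\lambda=0$.
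\end{proof}

\begin{theorem}\label{general}
Suppose that there is a unital homomorphism $\ZZ_{p,q}\to A$ with $p,q\geq240$. Then every quasi-state on $A$ is the sum of a bounded selfadjoint linear functional and a bounded 2-quasitrace.
\end{theorem}

\begin{proof}
Let $\rho$ be a quasi-state. By Lemma \ref{partition} (i) and Proposition \ref{localdecomposition}, there is a bounded 2-quasitrace $\tau$ on $D$ such that $\rho-\tau$ is linear on $D$. By (Q1) and (Q2), $\tau$ extends to a lower semicontinuous 2-quasitrace on $A$. The $e_i$ commute, and each is unitarily conjugate to an element of $D$. So $\tau(1)=\sum_i\tau(e_i)<\infty$, and the extension is bounded. Now apply Proposition \ref{global}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \cite[Proposition 4.9]{ngrobert}, there is a unital homomorphism $\ZZ_{240,241}\to A$. So Theorem \ref{general} gives the decomposition. If all bounded 2-quasitraces are traces, it follows that all quasi-states are linear. Conversely, a nonzero bounded 2-quasitrace is a multiple of a quasi-state. The last assertion follows from (Q3) and (Q4).
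\end{proof}

\begin{example}
Every quasi-state is linear on each of the following $\Cstar$-algebras.
\begin{enumerate}[(i)]
\item Unital exact $\ZZ$-stable $\Cstar$-algebras, including $\ZZ$ itself. These are pure by \cite{rordam04}.
\item The algebras $\Cstar_r(\mathbb F_n)$, for $2\leq n\leq\infty$. They are simple and exact, have a unique tracial state, and have strict comparison \cite{agkp}. Hence they are pure.
\item The infinite reduced free products of \cite[Example 4.11]{ngrobert}, which need not be exact.
\item The algebras $M_n(B)$, where $B$ is unital and exact and $n\geq240$. Here we use Theorem \ref{general} and the evaluation map $\ZZ_{n,n+1}\to M_n$.
\end{enumerate}
There are unital $\Cstar$-algebras $B$ with a bounded 2-quasitrace that is not a trace; see \cite{quasitrace}. For such a $B$, the algebra $M_{240}(B)$ shows that the quasitrace cannot be omitted from Theorem \ref{general}. We have made no attempt to optimize the number $240$.
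\end{example}

\section{Maps preserving commutative subalgebras}\label{maps}

In the proof of Theorem \ref{jordan}, orthogonality takes the place of any assumption on quasitraces.

\begin{proof}[Proof of Theorem \ref{jordan}]
Let $D\subseteq A$ be as in Lemma \ref{partition}, and let $\pi$ be a homomorphism as in Definition \ref{defsmall}. Fix $a,b\in D_\sa$. For $k=0,1$, put
\[
d_k=\Phi\big(\pi((a+b)\otimes e_{kk})\big)-\Phi\big(\pi(a\otimes e_{kk})\big)-\Phi\big(\pi(b\otimes e_{kk})\big).
\]
For every state $\omega$ on $B$, the function $\omega\circ\Phi$ is a quasi-state on $A$. Theorem \ref{corners} gives $\omega(d_0)=\omega(d_1)$. Hence $d_0=d_1$.

On the other hand, orthogonal selfadjoint elements commute, so $\Phi$ takes them to orthogonal elements. It follows that $d_0d_1=0$. Thus $d_0^2=0$, and $d_0=0$ because it is selfadjoint.

We have shown that each $\omega\circ\Phi$ is linear on $D$. By Proposition \ref{global} with $\tau=0$, it is linear on $A$. So $\Phi$ is linear. Since it preserves squares, it is a Jordan homomorphism.
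\end{proof}

Let $\mathcal C(A)$ denote the set of commutative $\Cstar$-subalgebras of $A$ that contain its unit, ordered by inclusion.

\begin{corollary}
Let $A$ and $B$ be unital $\Cstar$-algebras, with $A$ pure. Every order isomorphism $\mathcal C(A)\to\mathcal C(B)$ is induced by a Jordan $*$-isomorphism $A\to B$. If $A$ is also simple, this map is an isomorphism or an anti-isomorphism.
\end{corollary}

\begin{proof}
By Hamhalter's theorem \cite{hamhalter11}, any order isomorphism $\mathcal C(A)\to\mathcal C(B)$ is induced by a bijection $\Phi\colon A_\sa\to B_\sa$ that restricts to an algebra isomorphism from the selfadjoint part of each $C\in\mathcal C(A)$ onto that of its image. Theorem \ref{jordan} shows that $\Phi$ is linear, so it extends to a Jordan $*$-isomorphism. For the last assertion, apply to $\Phi^{-1}$ Herstein's theorem \cite{herstein} that a Jordan homomorphism onto a prime complex algebra is a homomorphism or an anti-homomorphism.
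\end{proof}

\section{Approximate quasi-states}

Ng and Robert obtained constants independent of the algebra by showing that strict comparison by traces passes to products. Their argument applies here as well, because the hypothesis of Theorem \ref{general} also passes to products. We write $[0,1]_A$ for the set of positive contractions in $A$.

\begin{theorem}
For every $\epsilon>0$ there is $\delta>0$ with the following property. Let $A$ be a unital pure $\Cstar$-algebra with strict comparison of positive elements by traces. Let $\rho\colon[0,1]_A\to[0,1]$ be a function such that
\[
|\rho(a+b)-\rho(a)-\rho(b)|\leq\delta
\]
whenever $a,b,a+b\in[0,1]_A$ and $ab=ba$. Then
\[
|\rho(a+b)-\rho(a)-\rho(b)|\leq\epsilon
\]
whenever $a,b,a+b\in[0,1]_A$.
\end{theorem}

\begin{proof}
Suppose that this fails for some $\epsilon$. For each $n$, choose a counterexample $A_n,\rho_n,a_n,b_n$ with $\delta=1/n$, and put $A=\prod_nA_n$. There is a unital homomorphism $\ZZ_{240,241}\to A$. As shown in the proof of \cite[Theorem 4.1]{ngrobert}, $A$ has strict comparison of positive elements by traces. By (Q4) and Theorem \ref{general}, all quasi-states on $A$ are linear.

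Fix a free ultrafilter $\mathcal U$ on $\N$, and define $\rho((x_n)_n)=\lim_{\mathcal U}\rho_n(x_n)$ on $[0,1]_A$. This function is nonnegative, and it is additive on commuting elements whose sum is a contraction. On each commutative unital $\Cstar$-subalgebra it therefore extends uniquely to a positive linear functional. By uniqueness, these extensions agree on intersections. Thus $\rho$ extends to a nonnegative multiple of a quasi-state, or to zero, and in either case it is linear. But $a=(a_n)_n$ and $b=(b_n)_n$ satisfy $|\rho(a+b)-\rho(a)-\rho(b)|\geq\epsilon$, a contradiction.
\end{proof}

\end{document}
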